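\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\BH}{\mathbb{H}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}(2,\BC)}
\newcommand{\pf}{\noindent\emph{Proof:} }

\begin{document}
\title{The minimum-volume hyperbolic 3-manifold with five cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
J{\o}rgensen and Thurston showed that the volumes of orientable hyperbolic 3-manifolds are well-ordered, and that the first $n$-fold limit point among them is the least volume of a manifold with $n$ cusps. For $n=0$ the least volume is that of the Weeks manifold, by the work of Gabai, Meyerhoff, and Milley (\cite{gmm}, \cite{milley}). Write $V_3=1.0149416\ldots$ and $V_8=3.66386\ldots$ for the volumes of the regular ideal tetrahedron and octahedron. For cusped manifolds we have the following, from \cite{cm}, \cite{agol2}, \cite{yos}, and \cite{adams}:

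\begin{theorem}(Cao and Meyerhoff; Agol; Yoshida; Adams)
\begin{itemize}
\item The least volume of an orientable hyperbolic 3-manifold with one, two, or four cusps is $2V_3$, $V_8$, or $2V_8$ respectively.
\item A hyperbolic 3-manifold with $n$ cusps has volume at least $nV_3$.
\end{itemize}\qed
\end{theorem}
For partial results on three cusps see \cite{zhang}. Agol conjectured in \cite{agol2} that for $n\le 10$ the least volume is attained by the complement of a minimally twisted chain link. For $n=5$ this is the complement $M_5$ of the link L10n113. It is made of ten regular ideal tetrahedra, and its Dehn fillings include the magic manifold s776 and most of the original SnapPea cusped census (\cite{mpr}).

In this paper we prove the five-cusped case of Agol's conjecture. We deduce it from a sharp inequality which doubles Adams's bound.

\begin{theorem}
If $M$ is a complete orientable hyperbolic 3-manifold with five cusps and $\Vol(M)\le 10V_3=10.149\ldots$, then $M$ is homeomorphic to $M_5$.
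\label{thrm:five}
\end{theorem}

\begin{theorem}
If $M$ is a complete orientable finite-volume hyperbolic 3-manifold with $n\ge 5$ cusps, then $\Vol(M)\ge 2nV_3$. Equality holds only for $M_5$.
\label{thrm:linear}
\end{theorem}

Note that the inequality fails for $n=2$, $3$, and $4$. For large $n$ Agol conjectures that the least volume is asymptotic to $nV_8$; we do not prove this, nor the cases $6\le n\le10$ of his first conjecture. Theorem \ref{thrm:five} also implies that an orientable five-cusped manifold requires at least ten ideal tetrahedra (\cite{as}) and that only $M_5$ can be built from ten, which was recently found by computer enumeration (\cite{li}).

We prove Theorem \ref{thrm:linear} one cusp at a time. In section 2 we show that horoball neighbourhoods with boundary area $\pi$ are embedded and disjoint, and that the region nearest to a cusp has volume greater than $2V_3$ unless several large horoballs are visible from that cusp. In section 3 we show that such horoballs force many further horoballs to be visible from the neighbouring cusps. In sections 4 and 5 we show that there is no room for these except in one configuration, and in section 6 we identify that configuration with $M_5$. The technique of placing overlapping disks around the centres of horoballs and counting the overlaps comes from \cite{cm} and \cite{gmm}.

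A word about computation: the proof uses no computer search. The decimals below are values of explicit elementary functions, and can be checked with a calculator.

\section{Horoball size bounds}

From now on $M=\BH^3/\Gamma$ is as in Theorem \ref{thrm:linear}. The \emph{type} of a parabolic fixed point of $\Gamma$ is the corresponding cusp of $M$. At each parabolic point take the horoball whose boundary has area $\pi$ modulo its stabilizer. The \emph{size} of a pair of distinct parabolic points is $d(p,q)=e^{-t}$, where $t$ is the signed distance between their horoballs.

Place a point $p$ of type $A$ at infinity, with its horoball at height $1$. Its stabilizer is a lattice $\Lambda_A\subset\BC$ of covolume $\pi$, and the horoball at $q\in\BC$ has diameter $d(p,q)$. We call this picture the \emph{diagram} of $A$. A \emph{ball} in the diagram is a $\Lambda_A$-orbit of parabolic points $q\in\BC$. Its size is $d(p,q)$, and the points of the orbit are its \emph{lifts}. We will use the standard formula
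\begin{equation}
|q-r|^2=\frac{d(p,q)\,d(p,r)}{d(q,r)}.
\label{eq:dist}
\end{equation}
If $q=0$ and $d=d(p,q)$, then $z\mapsto d/z$ takes the diagram of $A$ to the diagram of the type of $q$.

\begin{proposition}
We have $d(p,q)\le 1$ for all $p\ne q$, and $d(p,q)\le 1/2$ if $p$ and $q$ have the same type.
\label{prop:size}
\end{proposition}

The second assertion is due to Agol (\cite{agol3}). We prove both by a paradoxical decomposition in the manner of Culler and Shalen (\cite{cs2}), an approach suggested in \cite{agol3}.

\smallskip
\pf Let $P$ and $Q$ be the stabilizers of $p=\infty$ and $q=0$. If the types differ, let $H=\langle P,Q\rangle$ and $G=P*Q$. Otherwise choose $g\in\Gamma$ with $g(q)=p$, and let $H=\langle P,g\rangle$ and $G=P*\langle g\rangle$. We first show that $G\to H$ is an isomorphism.

Every finite cover of $M$ has at least five cusps, and so has first Betti number at least five. Hence $H$ has infinite index. It contains $\BZ^2$, so it is not a virtual fibre group. By tameness and the covering theorem (\cite{agol1}, \cite{cg}, \cite{can}), $H$ is geometrically finite, and $\BH^3/H$ is the interior of a compact manifold $N$ with $\chi(N)\le-1$. Let $k$ be the number of tori in $\partial N$. By Thurston's bound (\cite[Proposition 3.2.1]{cs1}), the $\SL$ character variety of $H$ has dimension at least $k-3\chi(N)$ at a lift of the holonomy. Thus $\mathrm{Hom}(H,\SL)$ has dimension at least $k+6$, which is at least $8$ in the first case and $7$ in the second. The variety of commuting pairs in $\SL$ is irreducible of dimension $4$ (\cite{rich}), so $\mathrm{Hom}(G,\SL)$ is irreducible of dimension $8$ or $7$ respectively. Therefore every representation of $G$ factors through $H$. Since $G$ has faithful representations by Klein combination, $G=H$.

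The limit set of $H$ has measure zero, so up to a null set the sphere is the disjoint union of the sets $hF$, $h\in H$, for some measurable $F$. Let $d=d(p,q)$. For any measurable $U\subset\BC$ we have
\[
\int_U 1+\int_{\BC-U}\frac{d^2}{|z|^4}\ \ge\ \int_\BC\min\left(1,\frac{d^2}{|z|^4}\right)=2\pi d.
\]
In the first case let $U$ be the union of the sets $hF$ for which the reduced word $h$ begins with a letter of $Q$. The $P$-translates of $U$ are disjoint, and so are the $Q$-translates of $\BC-U$. The two integrals on the left are the areas of these sets in the two diagrams, so each is at most $\pi$. Hence $d\le1$.

In the second case let $U$ and $U'$ correspond to the words beginning with $g^{-1}$ and with $g$. Then $U'=g(\BC-U)$, so the left side is the area of $U\cup U'$. The $P$-translates of this set are disjoint, so $2\pi d\le\pi$.\qed

\smallskip
By \eqref{eq:dist}, distinct lifts of balls of sizes $d$ and $d'$ are at distance at least $\sqrt{dd'}$, and at least $\sqrt{2dd'}$ if they have the same type. In particular, if the diagram of $A$ has a ball of size $d$ then non-zero elements of $\Lambda_A$ have length at least $\sqrt2\,d$.

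The \emph{cell} of a cusp is the set of points of $M$ for which the signed distance to the horoballs of that cusp is least. The volumes of the cells sum to $\Vol(M)$. Call a ball \emph{large} if its size exceeds $\eta=0.64$. A large ball in the diagram of $A$ cannot have type $A$. Define
\[
\psi(d)=\frac\pi2\left(\frac d\eta-1-\log\frac d\eta\right)
\]
for $d\ge\eta$, and $\psi(d)=0$ for $d\le\eta$. This function is non-decreasing and convex, both in $d$ and in $\log d$. In particular
\begin{equation}
\psi(d)+\psi(d')\le\psi(1)+\psi(dd')\qquad\text{for }d,d'\le1.
\label{eq:psi}
\end{equation}

\begin{lemma}
If the cell of $A$ has volume at most $2V_3$, then the sizes $d_i$ of the large balls in the diagram of $A$ satisfy
\begin{equation}
\sum\psi(d_i)\ \ge\ \Psi:=\frac{\pi}{2\eta}-2V_3=0.424486\ldots\,.
\label{eq:main}
\end{equation}
\label{lem:cell}
\end{lemma}

\pf The cell lifts to the region lying above the hemispheres of radius $\sqrt d$ centred at the lifts of the balls, where $d$ is the size of the ball. If $h(z)$ is the height of the highest hemisphere over $z$, the volume is the integral of $1/(2h^2)$ over $\BC/\Lambda_A$. The region above height $\sqrt\eta$ has volume $\pi/(2\eta)$. A hemisphere with $d>\eta$ removes from it a cap of volume
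\[
\pi\int_\eta^d\left(\frac1{2\eta}-\frac1{2s}\right)ds=\psi(d),
\]
and the other hemispheres remove nothing.\qed

\smallskip
It therefore suffices to show that if \eqref{eq:main} holds for some cusp then $M=M_5$.

\section{Packing bounds}

We will use the following result from \cite{flo}:

\begin{theorem}(Florian) A packing of the plane by disks whose radii lie in an interval $[qR,R]$ has density at most
\[
s(q)=\frac{\pi q^2+2(1-q^2)\arcsin\big(q/(1+q)\big)}{2q\sqrt{1+2q}}.
\]
\end{theorem}

Let $r(d)=\sqrt d-1/2$ and $f(d)=4r(d)^2=(2\sqrt d-1)^2$; note that $f$ is convex. Define the \emph{weight} $\phi(d)$ of a ball of size $d$ to be $f(d)$ if $d\ge0.6$, to be $0.8f(d)$ if $0.5<d<0.6$, and to be $0$ otherwise.

\begin{lemma}
The total weight of the balls in any diagram is at most $K=3.655$. The total weight of those of size at least $0.82$ is less than $3.632$.
\label{lem:pack}
\end{lemma}

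\pf For $d,d'\le1$ we have $r(d)+r(d')\le\sqrt{dd'}$. So the disks of radius $r(d)$ about the lifts of the balls of size $d>1/2$ form a packing, and its density is $\frac14\sum f(d)$. By Florian's theorem, the sum of $f(d)$ over the balls of size greater than $0.5$, at least $0.6$, or at least $0.82$ is less than $3.684$, $3.655$, or $3.632$ respectively. If some size lies strictly between $0.5$ and $0.6$, the total weight is less than $3.684-0.2f(0.5)<K$.\qed

\smallskip
Given a set $S$ of cusps, a \emph{hole} for $S$ in a diagram is a point at distance at least $\sqrt d$ from all lifts of each ball with type in $S$, where $d$ is the size of that ball.

\begin{lemma}
If $S$ is a non-empty proper subset of the cusps, then the diagram of some cusp in $S$ has a hole for $S$. Suppose that this diagram has a large ball of size $d_0$. If we count only balls with types in $S$, then the bounds of Lemma \ref{lem:pack} remain valid after adding a weight of $\min(1,2d_0^2)$ for the hole.
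\label{lem:hole}
\end{lemma}

\pf Take a parabolic point $r$ whose type is not in $S$. Among the points $p$ with type in $S$ choose one maximizing $d(p,r)$, and place it at infinity. By \eqref{eq:dist}, $r$ is a hole. The disk of radius $\min(1/2,d_0/\sqrt2)$ about $r$ and its translates can be added to the packing, and this radius exceeds $r(0.82)$.\qed

\smallskip
Now fix a cusp $A$ and write $\Lambda=\Lambda_A$. Let $i$ and $j$ be large balls in its diagram, of different types $X$ and $Y$ and of sizes $d_i$ and $d_j$. Put a lift of $i$ at $0$. Each lift $z$ of $j$ \emph{determines} a ball of type $Y$ in the diagram of $X$, namely the ball with a lift at $d_i/z$. Its size is $d_id_j/|z|^2$. We say $i$ and $j$ are \emph{linked} if two different lifts of $j$ determine the same ball, and this ball has size greater than $1/2$. We then call these lifts \emph{link vectors} at $i$, and call this size the size of the link. (Geometrically, a link corresponds to a thrice-punctured sphere meeting the cusps $A$, $X$, and $Y$.) Let
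\[
\alpha=\frac{\pi}{2\sqrt3}=0.90689\ldots\,.
\]

\begin{lemma}\label{lem:links}
\leavevmode
\begin{enumerate}
\item Two lifts of $j$ which determine the same ball of size greater than $1/2$ have the form $\pm u$, where $2u$ is primitive in $\Lambda$. In this case $\pm u$ are also link vectors at $j$.
\item If $u$ and $v\ne\pm u$ are link vectors at $i$, then $2u$, $2v$ is a basis of $\Lambda$, and $2d_i/u$, $2d_i/v$ is a basis of $\Lambda_X$. Moreover
\[
d_i=|u||v|,\qquad |\mathrm{Im}(u\bar v)|=\pi/4,\qquad |\mathrm{Re}(u\bar v)|=\sqrt{d_i^2-\pi^2/16}.
\]
In particular $u$ and $v$ are lifts of different balls $j$ and $k$, and the product of the sizes of the two links is $d_jd_k$.
\item A ball determined by a link vector to $j$ is not determined by a lift of any other large ball.
\item If three balls are pairwise linked, then each has size $\alpha$, and $\frac12\Lambda$ is an equilateral lattice with side $\sqrt\alpha$.
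\end{enumerate}
\end{lemma}

\pf (1) Suppose $u'=\lambda(u)=\nu(u)$, where $\lambda\in\Lambda$ is non-trivial and $\nu\in\Gamma$ fixes $0$. Then $\lambda^{-1}\nu$ fixes the parabolic point $u$, so its derivative at $u$ is $1$. Since $\nu$ has the form $z/(1+cz)$, this derivative is $(u'/u)^2$. Hence $u'=-u$. The same element fixes $u$ and sends $0$ to $2u$, which gives the last assertion. Finally $|2u|^2<8d_id_j$, while non-zero elements of $\Lambda$ have squared length at least $2d_id_j$. So $2u$ is primitive.

(2) By (1), $u$ and $v$ are not parallel; let $\theta$ be the angle between them. The parallelograms spanned by $2u,2v\in\Lambda$ and by $2d_i/u,2d_i/v\in\Lambda_X$ have areas
\[
4|u||v|\sin\theta=m\pi,\qquad \frac{4d_i^2\sin\theta}{|u||v|}=m'\pi
\]
for positive integers $m$ and $m'$. Multiplying gives $mm'\le16/\pi^2$. So $m=m'=1$, and the assertions follow.

(3) Let the link have vector $u$ and size $\delta$, and work in the diagram of $X$, with $a=d_i/u$. Then $|2a|^2=4d_i\delta/d_j<8d_i\delta$, so $2a$ is primitive in $\Lambda_X$ as before. If another large ball $k$ determines the same ball, there is $b\in a+\Lambda_X$ with $b\neq\pm a$ and $d_k=d_i\delta/|b|^2$. If $b$ is parallel to $a$, then $|b|\ge3|a|$ and $d_k\le1/9$. Otherwise $2|a||b|\ge\pi$, and $d_jd_k\le4/\pi^2<\eta^2$. Both are impossible.

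(4) By (2) we may take the link vectors to be $u$, $v$, and $w=u-v$. The balls have lifts at the vertices of the triangle $0,u,v$, and the size of each is the product of the two sides which meet it. Also by (2), the diagrams of their three types contain congruent configurations, with congruent lattices. By Lemma \ref{lem:hole}, applied to these four cusps, the configuration has a hole.

Say $w$ is a longest side. The lifts of the balls at $u$ and $v$ alternate along rows parallel to $w$, and $0$ lies on a line midway between two rows. The sizes of these balls are $|u||w|\ge|u|^2$ and $|v||w|\ge|v|^2$, so both of the closed disks of radius $\sqrt d$ about $u$ and $v$ contain $0$. If either inequality is strict, consecutive disks of the row cut overlapping chords from the midline. Then the open disks cover the plane and there is no hole. So the triangle is equilateral, and its area is $\pi/8$.\qed

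\smallskip
Next we count overlaps. Let $I$ be a set of large balls in the diagram of $A$, and write $r_i=r(d_i)$ and $x_i=f(d_i)$. Place a disk $D_i$ of radius $\sqrt2\,r_i$ about each ball of $I$ in the torus $\BC/\Lambda$. It is embedded and has area $\pi x_i/2$. Disks about balls of the same type do not overlap.

If a pair of lifts of $i$ and $j$ has size $\delta$, their distance is at least $(r_i+r_j)/\sqrt\delta$. Given the distance between the centres of two disks and the sum of their radii, the area of their intersection is greatest when the radii are equal, as one sees by slicing parallel to the line of centres. So the two disks overlap in area at most $(r_i+r_j)^2L(\delta)$, where $L(\delta)=0$ for $\delta\le1/2$, and otherwise
\[
L(\delta)=\arctan\sqrt{2\delta-1}-\frac{\sqrt{2\delta-1}}{2\delta}.
\]
On $[1/2,1]$ the ratio $L(\delta)/\delta$ is increasing. The ratio $L/f$ rises from $0$, through $0.158\ldots$ at $\delta=0.6$, to a single maximum $0.2891\ldots$ near $\delta=0.9$. Thus
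\begin{equation}
L(\delta)\le0.2854\,\delta,\qquad L(\delta)\le0.29\,\phi(\delta).
\label{eq:L}
\end{equation}
Note also that $(r_i+r_j)^2$ is at most $d_id_j$ and at most $(x_i+x_j)/2$.

For $i,j\in I$ of different types let $\ell_{ij}=\ell_{ji}$ be the sum of $\phi(d(q,r))$, where $q$ is a fixed lift of $i$ and $r$ runs over the lifts of $j$. Let $R_i=\sum_j\ell_{ij}$. If $e$ is the area of some part of the torus missed by the disks, then
\begin{equation}
\frac\pi2\sum x_i+e\ \le\ \pi+0.145\sum x_iR_i.
\label{eq:overlap}
\end{equation}

To bound the right side, let $W_{XY}=W_{YX}$ be the total weight of the balls of type $Y$ in the diagram of $X$. By Lemma \ref{lem:links}, if $i$ and $j$ have types $X$ and $Y$ then $\ell_{ij}\le W_{XY}$, except that if they are linked then one term is counted twice. Each ball of $I$ of type $X$ also gives a ball of type $A$, of the same size, in the diagram of $X$. Hence for each type $X$ occurring in $I$,
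\begin{equation}
\sum_{i\text{ of type }X}x_i+\sum_{Y}W_{XY}+h_X\le K.
\label{eq:room}
\end{equation}
Here $Y$ runs over the other types occurring in $I$. The term $h_X$ is the weight of a hole in the diagram of $X$ for the set consisting of $A$ and the types in $I$, or $0$ if there is no hole. If $I$ has at most three types then this set is proper, so there is a hole in the diagram of $A$ or of one of these types.

Finally, put
\[
\beta(x)=\frac\pi2x-0.145\,x(K-x)=(1.04082\ldots)\,x+0.145\,x^2.
\]
When the balls of $I$ all have different types, we can treat the repeated terms separately and obtain
\begin{equation}
\sum\beta(x_i)+e+0.145\sum h_ix_i\ \le\ \pi+\sum_{\text{links}}(r_i+r_j)^2L(\delta_{ij}).
\label{eq:distinct}
\end{equation}
Here $h_i$ is the hole term for the type of $i$, and $\delta_{ij}$ is the size of the link. We call the last sum the \emph{cost} of the links.

\section{Bounding three balls}

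\begin{proposition}
The sizes of any three large balls in a diagram sum to less than $2.82$.
\label{prop:three}
\end{proposition}

\pf Suppose not, and let $I$ consist of these three balls in the diagram of $A$. Each has size at least $0.82$ and weight greater than $0.657$. By convexity $\sigma=\sum x_i\ge3f(0.94)>2.645$. A hole has weight $1$, so by Lemma \ref{lem:hole} it is not in the diagram of $A$. There are three cases.

\smallskip
\emph{No links.} The balls do not all have the same type, since the disks $D_i$ have total area greater than $\pi$. If they have three types, the left side of \eqref{eq:distinct} exceeds $3\beta(0.881)+0.145(0.657)>3.18$, while the right side is $\pi$. If they have two types $X$ and $Y$, adding the two inequalities \eqref{eq:room} gives $W_{XY}\le K-(\sigma+1)/2$. Then $\sum x_iR_i\le(\sigma+1)W_{XY}\le K^2/2$. The left side of \eqref{eq:overlap} is now greater than $4.15$ and the right side is less than $4.12$.

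\smallskip
\emph{One link.} Let $i$ and $j$ be linked, with link vector $u$, and let $k$ be the third ball. The lifts of $i$ and $j$ alternate along rows parallel to $u$, which are $\pi/(2|u|)$ apart. A lift of $k$ lies between two adjacent rows. On each of these rows, join it to the two consecutive lifts between which it projects. This gives two triangles with total area $\pi/4$. Each has squared sides
\[
s\,d_id_k,\qquad s'd_jd_k,\qquad s_0\,d_id_j,
\]
where $s,s'\ge1$ and $1\le s_0\le2$. We claim that its area is at least
\begin{equation}
0.3774+0.0322\min\big(1,(s+s'-2)/0.57\big).
\label{eq:tri}
\end{equation}

The pairs $(s,s')$ for which neither base angle is obtuse form a convex set containing $(1,1)$, and on this set the area increases with $s$ and $s'$. So we may assume $s+s'\le2.57$. By Heron's formula the squared area is a Lorentzian quadratic form in the squared sides, so the area is a concave function of them. The three products $d_id_k$, $d_jd_k$, $d_id_j$ lie in $[0.82,1]$ and have sum at least $2.64$. It therefore suffices to check the claim when $(s,s')$ is $(1,1)$ or $(1.57,1)$, when $s_0$ is $1$ or $2$, and when each product is $0.82$ or $1$, not all being $0.82$. For $(1,1)$ the least area is $0.37749\ldots$, with squared sides $1,0.82,0.82$. For $(1.57,1)$ it is $0.40962\ldots$, with squared sides $1.57,0.82,0.82$. This proves the claim.

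Since $2(0.3774)+0.0322>\pi/4$, \eqref{eq:tri} shows that the four numbers $s,s'$ coming from the two triangles sum to less than $4.57$. Their reciprocals are the sizes of four pairs, and each exceeds $0.63$. So the type of $k$ differs from those of $i$ and $j$. As $k$ is not linked to either, we obtain four distinct balls in the diagram of that type. Since $f(1/s)$ is convex in $s$, this diagram has total weight at least $x_k+4f(1/1.1425)>3.69$, contradicting Lemma \ref{lem:pack}.

\smallskip
\emph{At least two links.} Let $i$ be linked to $j$ and $k$, with link vectors $u$ and $v$ making a non-obtuse angle. By Lemma \ref{lem:links}(4), $j$ and $k$ are not linked. Put $d=d_i$ and $\kappa=\sqrt{d^2-\pi^2/16}$. We have $|u|/|v|=|u|^2/d\ge d_j\ge0.82$, and similarly $|v|/|u|\ge0.82$. Hence
\[
1.82-d\ \le\ d_jd_k\ \le\ |u-v|^2\ \le\ 2.04\,d-2\kappa.
\]
The function $3.04d-2\kappa-1.82$ is convex, and negative at $d=0.95$ and $d=1$. So $d<0.95$, and both links have size at least $d_jd_k>0.87$. The function $1.82-d-0.82(2.04d-2\kappa)$ is concave, and positive at $d=0.82$ and $d=0.95$. So $d_jd_k/|u-v|^2>0.82$.

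It follows that $j$ and $k$ have different types. Seen from a lift of $j$, the ball $k$ has lifts at $\pm(u-v)$, and these determine different balls. Together with the balls coming from $A$ and from $i$, the diagram of the type of $j$ thus has four balls of size at least $0.82$, with total weight at least $3f(0.82)+f(0.87)>2.7$. The same holds for $k$. The diagram of the type of $i$ has three balls of size at least $0.82$, whose sizes sum to at least $d+2\sqrt{1.82-d}>2.815$. Their total weight exceeds $2.635$. By Lemma \ref{lem:hole} none of these diagrams has room for a hole, a contradiction.\qed

\section{Bounding four balls}

Now suppose that \eqref{eq:main} holds for $A$, and list the sizes of its large balls as $d_1\ge d_2\ge\cdots$. Let $I$ consist of the first four. If there is a fifth, then the disk of radius $\sqrt{d_5}-1/\sqrt2$ about it overlaps no $D_i$, because
\[
\sqrt{d_id_5}-\sqrt2\,r_i-\big(\sqrt{d_5}-1/\sqrt2\big)=\big(\sqrt2-\sqrt{d_5}\big)\big(1-\sqrt{d_i}\big)\ge0.
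\]
So we take $e=\pi(\sqrt{d_5}-1/\sqrt2)^2$, or $e=0$ if there is no fifth large ball.

\begin{lemma}
There are four or five large balls. Moreover $d_4>0.683$, $x_4>0.42$, and
\begin{equation}
\sum_{i\le4}x_i>3,\qquad \sum_{i\le4}\beta(x_i)+e>\pi+0.478.
\label{eq:four}
\end{equation}
\label{lem:four}
\end{lemma}

\pf We first check that $f(d)$, $\beta(f(d))$, and $\pi(\sqrt d-1/\sqrt2)^2$ are increasing concave functions of $t=\psi(d)$ for $\eta\le d\le1$. Put $s=d^{-1/2}\in[1,5/4]$. Their derivatives in $d$ are $4-2s$, $(4-2s)\beta'(f(d))$, and $\pi(1-s/\sqrt2)$. The logarithmic derivatives in $s$ of the first two of these are at least $-2.5$, and that of the third is $-1/(\sqrt2-s)$. That of $1/\psi'(d)$ is $1/(5/4-s)-1/(5/4+s)$, which exceeds both $2.5$ and $1/(\sqrt2-s)$. So all three derivatives in $t$ increase with $s$, as required.

Put $t_i=\psi(d_i)$. We have $\psi(1)=0.182546\ldots$, and
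\[
\epsilon:=\Psi-2\psi(1)-\psi(0.82)=0.006906\ldots\,.
\]
If there were six or more large balls, then by concavity their total weight would be at least $2+f(0.82)+3f(\eta)>K$. By Proposition \ref{prop:three} and the convexity of $\psi$ we have $t_1+t_2+t_3\le\Psi-\epsilon$. So there is a fourth large ball, and $t_4\ge\epsilon/2$. This gives the bounds on $d_4$ and $x_4$.

Put $t_5=0$ if there is no fifth large ball; then $e$ is still concave in $t_5$. To prove \eqref{eq:four} we may scale the $t_i$ down until their sum is $\Psi$. They then lie in the polytope defined by
\[
0\le t_5\le t_4\le t_1,t_2,t_3\le\psi(1),\qquad t_4+t_5\ge\epsilon,\qquad \sum t_i=\Psi,
\]
and by concavity it suffices to check the vertices. Up to order, two vertices have $t_4+t_5=\epsilon$. At each of the others, every coordinate equals $0$, $t_4$, or $\psi(1)$. The eight possibilities are listed in figure \ref{fig:vertices}, and $\pi+0.478<3.620$.\qed

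\begin{figure}[ht]
\begin{center}
\begin{tabular}{|c|c|c|c|c||c|c|}
\hline
$d_1$&$d_2$&$d_3$&$d_4$&$d_5$&$\sum_{i\le4}x_i$&$\sum_{i\le4}\beta(x_i)+e$\\
\hline
1&1&0.82&0.701&--&3.114&3.624\\
1&1&0.82&0.683&0.683&3.084&3.634\\
1&1&0.772&0.772&--&3.149&3.663\\
1&1&0.747&0.747&0.747&3.061&3.636\\
1&0.867&0.867&0.867&--&3.233&3.751\\
1&0.834&0.834&0.834&0.834&3.051&3.658\\
0.904&0.904&0.904&0.904&--&3.258&3.776\\
0.874&0.874&0.874&0.874&0.874&3.026&3.645\\
\hline
\end{tabular}
\end{center}
\caption{The vertices of the polytope in Lemma \ref{lem:four}. All entries are truncated.}
\label{fig:vertices}
\end{figure}

\begin{proposition}
The four balls of $I$ have four different types.
\label{prop:types}
\end{proposition}

\pf Suppose not, and let $\sigma=\sum_{i\le4}x_i>3$. There is a hole, and its weight exceeds $2(0.683)^2>0.93$. It is not in the diagram of $A$, since $\sigma+0.93>K$. Balls of a single type have total weight at most $2$, because their disks $D_i$ do not overlap; so no three balls of $I$ have the same type. We will show that
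\begin{equation}
\sum x_iR_i\le\sum x_i(K-x_i)+3.29.
\label{eq:goal}
\end{equation}
Since $0.145(3.29)<0.478$, this contradicts \eqref{eq:overlap} and \eqref{eq:four}. Note that if $j$ and $j'$ have type $X$ and $i$ has type $Y\ne X$, then $\ell_{ij}+\ell_{ij'}\le2W_{XY}$ by Lemma \ref{lem:links}(3), whether or not there are links.

If there are only two types $X$ and $Y$, then \eqref{eq:room} gives $R_i\le2W_{XY}\le2K-\sigma-0.93<3.38$ for each $i$. Since $x_i\le1$, \eqref{eq:goal} follows.

Otherwise there are two balls of type $X$, with weights $a\ge b$, and one each of types $Y$ and $Z$, with weights $y\ge z$. Let $m$ be the number of links at the ball of weight $a$. Put $T=W_{XY}+W_{XZ}$, and let $P$ be the sum of $T$ and the number $\ell_{ij}$ for the balls of types $Y$ and $Z$.

The two values of $R_i$ for type $X$ have sum at most $2T$, and the first is at most $T+m$. The values for $Y$ and $Z$ have sum at most $2P$, and the first is at most $2(K-y)$. Hence
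\[
\sum x_iR_i\le(a+b)T+m(a-b)+2zP+2(y-z)(K-y).
\]
By \eqref{eq:room} we have
\begin{equation}
T\le K-a-b-h_X,\qquad T+2W_{YZ}\le2K-y-z-h_Y-h_Z,
\label{eq:T}
\end{equation}
and adding these gives $T+W_{YZ}<3.52$. To prove \eqref{eq:goal} it is therefore enough to show that
\[
E=3.29+2ab-m(a-b)+(a+b)h_X+(2z-y)(K-y)+z(K-z)-2zP
\]
is positive. Note that $(2z-y)(K-y)\ge(2z-1)(K-1)$.

Suppose first that $m=2$ and the balls of types $Y$ and $Z$ are not linked. Then $P<3.52$ and $2ab-2(a-b)\ge4b-2>-0.32$. So $E>0.315+1.925z-z^2>0$.

In all other cases $2ab-m(a-b)>0.26$. For $m\le1$ this follows from $b>0.42$. For $m=2$, Lemma \ref{lem:links}(4) gives $a=y=z=f(\alpha)=0.8183\ldots$, so that $b>0.54$, and again it follows. If the hole is in the diagram of $X$, then $(a+b)h_X>0.78$ and $P\le T+W_{YZ}+1<4.52$. So $E>1.675-0.075z-z^2>0$. Otherwise \eqref{eq:T} gives $P\le T+2W_{YZ}\le2K-y-z-0.93$, and
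\[
E>3.55-y(K-y)-z(1.795-z)\ge3.55-2.655-0.806>0.
\]
This completes the proof of Proposition \ref{prop:types}.\qed

\begin{proposition}
Some ball of $I$ is linked to each of the other three.
\label{prop:star}
\end{proposition}

\pf Suppose not. Then either there are at most two links in $I$, or the links form a triangle, or they form a path or cycle through all four balls. We obtain a contradiction in each case.

\smallskip
\emph{At most two links.} By \eqref{eq:distinct} and \eqref{eq:four} the cost of the links exceeds $0.478$. By \eqref{eq:L} it is at most $0.571$, so \eqref{eq:distinct} and the convexity of $\beta$ give $\sum x_i<3.3$. If no two links share a ball, the cost is then at most $0.2854(3.3)/2<0.478$.

So suppose $i$ is linked to $j$ and $k$, by links of sizes $\delta$ and $\delta'$. The cost is at most $0.2854\,d_i(d_j\delta+d_k\delta')$. Subject to $\delta\delta'=d_jd_k$ and $\delta,\delta'\le1$, this is greatest when one of the two sizes, say $\delta$, is $1$. It is then $0.2854\,d_id_j(1+d_k^2)$. If $d_k\le0.82$ we have $d_id_j(1+d_k^2)\le1.6724$. If $d_k\ge0.82$, Proposition \ref{prop:three} gives
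\[
d_id_j(1+d_k^2)\le\tfrac14(2.82-d_k)^2(1+d_k^2)\le1.6724,
\]
since the middle term is decreasing in $d_k$. So the cost is less than $0.478$.

\smallskip
\emph{A triangle.} By Lemma \ref{lem:links}(4) three of the balls have weight $x_0=f(\alpha)$, and their mutual overlaps have total area at most $6x_0L(\alpha)<1.162$. The remaining ball of $I$ has no links in $I$. If $x$ is its weight, counting overlaps as before gives
\[
\tfrac\pi2(3x_0+x)\le\pi+1.162+0.145(x_0+x)(K-x),
\]
and hence $x<0.72$. If there is a fifth large ball, then $x_5\le x$ and $x+x_5\le K-3x_0<1.2$. Now $\psi$ is convex as a function of the weight, and at the weights $0.72$ and $0.48$ it is less than $0.073$ and $0.011$. Since $\psi(\alpha)=0.10754\ldots$, we get $\sum\psi(d_i)<0.41$, contradicting \eqref{eq:main}.

\smallskip
\emph{A path or cycle.} Let the balls be $l,j,i,k$ in order along the path, so that $j$ and $k$ are not linked. Let $u$, $v$, and $v'$ be link vectors for $ij$, $ik$, and $jl$. By Lemma \ref{lem:links}(2) we may take the four balls to be the four cosets of $\Lambda$ in $\frac12\Lambda=\BZ u+\BZ v$. After a change of sign, $v'=v+2mu$ for an integer $m$. The same lemma gives $d_j\ge\pi/4$, and so
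\[
|\mathrm{Re}(u\bar v)|\le0.62\,d_i<d_id_j\le|u|^2.
\]
Similarly $|\mathrm{Re}(u\bar v')|<|u|^2$. Hence $m=0$, and $d_i=d_j=|u||v|$. Call this size $d$. By symmetry we may assume $d_k\ge d_l$.

We have $|u|^2\ge d^2$ and $|v|^2\ge dd_k$, so $0.536<|v|^2\le1$. The squared distance from any point of the plane to $\frac12\Lambda$ is therefore at most $\frac14\big(|v|^2+\pi^2/(16|v|^2)\big)<0.43<0.683\,\eta$. So there is no fifth large ball. Now \eqref{eq:main} gives $\psi(d)+\psi(d_k)\ge\Psi/2$, and by \eqref{eq:psi} we get $dd_k>0.772$.

Suppose $d\le0.84$. The balls $k$ and $l$ have lifts which differ by $u$, so $d_kd_l\le|u|^2\le d/d_k$. Thus $d_kd_l\le d^{2/3}<0.891$, and
\[
\sum\psi(d_i)\le2\psi(0.84)+\psi(1)+\psi(0.891)<0.41,
\]
contradicting \eqref{eq:main}. So $d>0.84$.

Choose the sign of $v$ so that $\mathrm{Re}(u\bar v)=\kappa=\sqrt{d^2-\pi^2/16}$, and put $w=u-v$ and $\rho=|v|/|u|$. Then $0.772<\rho<1.2$, so
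\[
|w|^2=(\rho+1/\rho)d-2\kappa\le2.068\,d-2\kappa<1.142.
\]
The number $d(u^2-uv+v^2)/(uv)$ has real part $(\rho+1/\rho)\kappa-d$, which lies between $-0.245$ and $0.281$. Its imaginary part has absolute value $|\rho-1/\rho|\pi/4<0.412$. Hence $|u^2-uv+v^2|<0.5$.

Now put a lift of $j$ at the origin and pass to the diagram of its type. The lifts $\pm w$ of $k$ determine balls at $\pm d/w$, of size $dd_k/|w|^2>1/2$. These are different balls of the same type, and the lattice of the diagram contains $2d/v-2d/u$. Therefore
\[
\frac{\sqrt2\,dd_k}{|w|^2}\le\left|\frac{2d}{w}+\frac{2d}{v}-\frac{2d}{u}\right|=\frac{2|u^2-uv+v^2|}{|w|}<\frac1{|w|}.
\]
This gives $|w|^2>2(0.772)^2>1.19$, a contradiction.\qed

\section{Identifying the chain link}

Call a diagram \emph{regular} if it has four balls of size $\alpha$ whose lifts form an equilateral lattice with side $\sqrt\alpha$, and if its translation group is twice that lattice.

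\begin{lemma}
If \eqref{eq:main} holds for $A$, then the diagrams of $A$ and of the four types in $I$ are regular. In each of them the types of the four balls are the other four of these cusps.
\label{lem:regular}
\end{lemma}

\pf Let $i$ be the ball given by Proposition \ref{prop:star}. By Lemma \ref{lem:links}(2), any two of its three link vectors form a basis of $\frac12\Lambda$, and the product of their lengths is $d_i$. So $\frac12\Lambda$ is equilateral with side $\sqrt\alpha$, the lifts of the four balls fill this lattice, and $d_i=\alpha$. Every point is within squared distance $\alpha/3$ of the lattice, so there is no fifth large ball.

Let the other balls have sizes $d_j\ge d_k\ge d_l$. Then
\[
\psi(d_j)+\psi(d_k)+\psi(d_l)\ge\Psi-\psi(\alpha)>0.3169.
\]
This exceeds $3\psi(0.904)$, so $d_j>0.904$. It also exceeds $\psi(1)+\psi(\alpha)+\psi(0.765)$. Since $d_jd_k\le\alpha$, \eqref{eq:psi} gives $d_l>0.765$, and then the convexity of $\psi$ gives $d_j+d_k+d_l>2.67$.

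The diagram of the type of $j$ has balls of sizes $d_j$, $d_j$, $d_jd_k/\alpha$, and $d_jd_l/\alpha$, coming from $A$, $i$, $k$, and $l$. If $j$ were not linked to both $k$ and $l$, it would have a fifth ball of size at least $d_jd_l/\alpha$. Since $d_j/\alpha>0.996$, these five sizes would sum to more than $0.996(2.67+0.904+0.765)>4.32$. Their total weight would exceed $5f(0.864)>K$. So $j$ is linked to both $k$ and $l$.

Every ball of $I$ now has at least two links. All link vectors have length $\sqrt\alpha$, since lifts which are further apart form pairs of size at most $1/(3\alpha)<1/2$. By Lemma \ref{lem:links}(2) all four sizes equal $\alpha$. The map $z\mapsto\alpha/z$ takes the six neighbours of a lift to a regular hexagon with side $\sqrt\alpha$, whose vertices are lifts of balls of size $\alpha$. So the same lemma shows that the other four diagrams are regular.\qed

\smallskip
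\noindent\emph{Proof of Theorems \ref{thrm:five} and \ref{thrm:linear}:} Suppose that the cell of some cusp has volume at most $2V_3$. By Lemmas \ref{lem:cell} and \ref{lem:regular} there is a set of five cusps whose diagrams are regular and have no hole for that set. By Lemma \ref{lem:hole} these are all the cusps of $M$.

Consider the ideal tetrahedra whose vertices are parabolic points and whose six edges have size $\alpha$. They are regular. A regular diagram has no room for another ball of size $\alpha$, so the tetrahedra at a given vertex are exactly those lying over the triangles of the lattice. Hence the reflection of such a tetrahedron in any of its faces is another one, and we obtain a tessellation $\mathcal T$ of $\BH^3$ by these tetrahedra.

Every parabolic point $r$ is a vertex of $\mathcal T$. For otherwise we could choose a vertex $p$ maximizing $d(p,r)$, and then, as in Lemma \ref{lem:hole}, $r$ would be at distance at least $\sqrt\alpha$ from every point of the lattice seen from $p$. So $\mathcal T$ contains all the tetrahedra under consideration, and $\Gamma$ preserves it. Each cusp torus consists of eight triangles, so $M$ is made of ten tetrahedra and $\Vol(M)=10V_3$.

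The stabilizer in $\Gamma$ of each vertex consists of the translations by twice its lattice. These stabilizers generate a subgroup $\Gamma_0$ which depends only on $\mathcal T$, and $\mathcal T$ is unique up to isometry. All of this applies to $M_5$, which has five cusps and volume $10V_3$. Since a link group is generated by meridians, $M_5=\BH^3/\Gamma_0$. Thus $M_5$ covers $M$, and as their volumes are equal, $M=M_5$.

Consequently, if $M\ne M_5$ then every cell has volume greater than $2V_3$, and $\Vol(M)>2nV_3$. This completes the proof of both theorems.\qed

\end{document}
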